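\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath,enumitem}
\usepackage[margin=2.55cm]{geometry}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F_2}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bB}{\mathbf B}
\newcommand{\bv}{\mathbf v}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\sm}{\setminus}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\test}{test}
\DeclareMathOperator{\est}{est}
\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\blow}{blow}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\opt}{opt}
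\DeclareMathOperator{\dec}{dec}

\title[Testing and estimating hypergraph properties]{Testing and estimating hypergraph properties are polynomially equivalent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using hypergraph regularity, Joos, Kim, K\"uhn and Osthus showed that a property of $k$-uniform hypergraphs is testable if and only if the distance to it can be estimated with a bounded number of queries. We prove that the two query complexities are polynomially related, and that the best possible degree of the polynomial is $2^{k+O(\log k)}$. For non-adaptive testers it is $\Theta(2^k)$. A polynomial relation was recently obtained for graphs by Carenini and Seth. Our equivalence extends, still with polynomial bounds, to non-deterministic testability and to a condition on blow-ups of random samples.
\end{abstract}
\maketitle

\section{Introduction}

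Suppose that a few random queries suffice to tell the objects with a property $\bP$ from those which are far from having it. How many queries are then needed to find out \emph{how far} a given object is from $\bP$? We study this question for $k$-uniform hypergraphs, or \emph{$k$-graphs}, where $k\ge2$.

For $k$-graphs $G,H$ on $V=[n]$, let $\dist(G,H):=|G\triangle H|/\binom nk$. A \emph{property} $\bP$ is a class of $k$-graphs closed under isomorphism, and $\dist(H,\bP)$ is the minimum of $\dist(G,H)$ over all $G\in\bP$ on $V$. We call $H$ \emph{$\alpha$-close} to $\bP$ if $\dist(H,\bP)\le\alpha$, and \emph{$\alpha$-far} otherwise. We disregard those $n$ for which $\bP$ has no $n$-vertex member. Algorithms may depend on $n$, and only their queries are counted. An algorithm is \emph{non-adaptive} if it chooses all its queries before seeing any answer.

\begin{definition}[Testability and estimability]\label{def:test}
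Let $\alpha\in(0,1)$. Consider a randomized algorithm which makes edge queries to an $n$-vertex $k$-graph $H$.
\begin{enumerate}[label=\rm(\roman*)]
\item It is an \emph{$(n,\alpha)$-tester} for $\bP$ if it accepts each $H\in\bP$, and rejects each $H$ that is $\alpha$-far from $\bP$, with probability at least $2/3$.
\item It is an \emph{$(n,\alpha)$-estimator} for $\bP$ if for each $H$ its output is $\dist(H,\bP)\pm\alpha$ with probability at least $2/3$.
\end{enumerate}
Let $\test_\bP(\alpha)$ be the least $Q\in\N\cup\{\infty\}$ such that for every $n$ there is an $(n,\alpha)$-tester making at most $Q$ queries, and define $\est_\bP(\alpha)$ likewise. We call $\bP$ \emph{testable}, respectively \emph{estimable}, if the corresponding function is finite for all $\alpha$.
\end{definition}

In \cite{JKKO}, estimability is phrased as the task of distinguishing $(\alpha-\beta)$-close inputs from $\alpha$-far ones. An $(n,\beta/2)$-estimator does this for all $\alpha$ at once. Our lower bound is proved for the decision task, so all our results hold under either convention.

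The systematic study of testing dense graphs began with Goldreich, Goldwasser and Ron~\cite{GGR}. Fischer and Newman~\cite{FN} proved that testable graph properties are estimable, and Alon, Fischer, Newman and Shapira~\cite{AFNS} characterized these properties in terms of Szemer\'edi partitions. Joos, Kim, K\"uhn and Osthus~\cite{JKKO} extended both results to all $k$: a $k$-graph property is testable if and only if it is estimable, if and only if it is `regular reducible'. These proofs rest on regularity lemmas, and the bounds they give are of at least tower type.

For graphs, the loss in passing from a tester to an estimator has since been reduced. Hoppen, Kohayakawa, Lang, Lefmann and Stagni~\cite{HKLLS} treated hereditary properties, and Fiat and Ron~\cite{FR} gave polynomial estimators for several specific ones. Gishboliner, Kushnir and Shapira~\cite{GKS} obtained a doubly exponential bound for all graph properties. Very recently, Carenini and Seth~\cite{CS} obtained a polynomial bound. We know of no earlier polynomial bound for any $k\ge3$.

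Our main theorem gives such a bound for every $k$. It involves two further notions. In the first, the tester is helped by a colouring of the $k$-sets. For $x\in V^q$ and $e\subseteq[q]$ we write $x_e:=\{x_i:i\in e\}$, and we call $x$ \emph{injective} if its entries are distinct.

\begin{definition}[Verifiability]\label{def:ver}
Fix $b,Q\in\N$, a set $\Sigma\subseteq\{0,1\}^b$ and $q\le\min\{kQ,n\}$. For $g:\binom Vk\to\{0,1\}^b$, let $H_g:=\{S:g(S)\in\Sigma\}$. Consider an algorithm which draws, from some fixed distribution, a $k$-graph $F$ on $[q]$ with at most $Q$ edges, and independently a uniformly random injective $x\in V^q$. It then accepts with a probability depending on $F$, $x$ and $(g(x_e))_{e\in F}$. This is an \emph{$(n,\alpha)$-verifier} for $\bP$ \emph{with $b$ bits and $Q$ queries} if
\begin{enumerate}[label=\rm(\roman*)]
\item every $H\in\bP$ on $V$ equals $H_g$ for some $g$ that is accepted with probability at least $2/3$,
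\item whenever $H_g$ is $\alpha$-far from $\bP$, the colouring $g$ is accepted with probability at most $1/3$.
\end{enumerate}
Let $\ver_\bP(\alpha)$ be the supremum over $n$ of the least possible value of $bQ$. We call $\bP$ \emph{verifiable} if this is finite for all $\alpha$.
\end{definition}

This covers non-deterministic testing, introduced by Lov\'asz and Vesztergombi~\cite{LV}. (A directed colouring is encoded by listing the colours of all orderings of a $k$-set.) They proved that non-deterministically testable graph properties are testable, and Gishboliner and Shapira~\cite{GS} gave explicit bounds. Karpinski and Mark\'o~\cite{KM1,KM2} extended this to $k$-graphs. Their bound, stated for parameters, is a tower of height $4k-3$.

The second notion does not refer to algorithms. For $r\le n$ and $v\in V$, let $\bar v\in[r]$ be congruent to $v$ modulo $r$. For injective $x\in V^r$, let $H\langle x\rangle$ be the $k$-graph on $V$ in which $S$ is an edge if and only if $\{x_{\bar v}:v\in S\}\in H$. So $H\langle x\rangle$ is a balanced $n$-vertex blow-up of the subgraph induced by $x$.

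\begin{definition}[Blow-up reducibility]\label{def:blow}
Let $\blow_\bP(\alpha)$ be the least $r\ge k$ such that for all $n\ge r$ and all $n$-vertex $k$-graphs $H$, at least two thirds of the injective $x\in V^r$ satisfy
$$\dist(H\langle x\rangle,\bP)=\dist(H,\bP)\pm\alpha.$$
We call $\bP$ \emph{blow-up reducible} if such an $r$ exists for all $\alpha\in(0,1)$.
\end{definition}

\begin{theorem}\label{thm:main}
For every $k\ge2$ and every $k$-graph property $\bP$, the following are equivalent:
\begin{enumerate}[label=\rm(\alph*)]
\item $\bP$ is testable;
\item $\bP$ is estimable;
\item $\bP$ is verifiable;
\item $\bP$ is blow-up reducible.
\end{enumerate}
Moreover, there is an absolute constant $C$ such that any $f,f'\in\{\test_\bP,\est_\bP,\ver_\bP,\blow_\bP\}$ satisfy
$$f'(\alpha)\le\big(2f(\alpha/16)/\alpha\big)^{Ck2^k}\qquad\text{for all }\alpha\in(0,1).$$
\end{theorem}

In particular, $\bP$ is \emph{easily testable}, meaning that $\test_\bP(\alpha)$ is bounded by a polynomial in $1/\alpha$, if and only if any one of the other three functions is so bounded. Condition (d) takes the place of regular reducibility, to which it is qualitatively equivalent by~\cite{JKKO}. It carries less structural information, and we make no claim about the complexity of the regularity instances in~\cite{JKKO}. The substance of Theorem~\ref{thm:main} is the implication (c)$\Rightarrow$(b), which we prove in the following form.

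\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ such that the following holds. Suppose that a $k$-graph property $\bP$ has an $(n,\beta/2)$-verifier with $b$ bits and $Q$ queries, where $\beta\in(0,1)$. Then $\bP$ has a non-adaptive $(n,\beta)$-estimator which makes at most
$$\big(C^k\,b\,Q^5\beta^{-4}\big)^{2^{k+1}}$$
queries.
\end{theorem}

A non-adaptive tester with $Q$ queries yields a verifier with one bit and $Q$ queries. For an adaptive tester, $Q$ is replaced by $(3Q)^k$. Our second main result shows that the exponential growth of the degree with $k$ cannot be avoided, even when no colours are used.

\begin{theorem}\label{thm:lower}
For every $k\ge3$ there is a $k$-graph property $\bP$ which has a non-adaptive $(n,\alpha)$-tester with $O_k(\alpha^{-2})$ queries for all $n$ and $\alpha$, but which satisfies
$$\est_\bP(\beta)=\Omega_k\big(\beta^{-2^k/12}\big).$$
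\end{theorem}

Let $e_k$ be the infimum of all $t$ such that $\est_\bP(\beta)=O_k\big((\test_\bP(\beta/2)/\beta)^t\big)$ holds for all $k$-graph properties. For $k\ge3$ the two theorems give
$$2^k/36\le e_k\le10k2^k.$$
If only non-adaptive testers are admitted, the corresponding exponent lies between $2^k/36$ and $10\cdot2^k$. We do not know whether the extra factor $k$ is needed for adaptive testers.

The proof of Theorem~\ref{thm:upper} does not use that $\bP$ is closed under isomorphism. So it also applies to properties of ordered $k$-graphs that can be tested by inspecting a random induced subgraph. For ordered graphs, the qualitative statement is due to Ben-Eliezer and Fischer~\cite{BF}.

\medskip

Section~\ref{sec:sketch} outlines the proofs and their relation to earlier arguments, and Section~\ref{sec:tools} collects standard tools. Section~\ref{sec:arity} contains the key reduction. From it we derive Theorem~\ref{thm:upper} in Section~\ref{sec:upper} and Theorem~\ref{thm:main} in Section~\ref{sec:blow}. Sections~\ref{sec:forms} and~\ref{sec:lower} prove Theorem~\ref{thm:lower}, and Section~\ref{sec:app} gives two applications.

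\section{Proof sketch}\label{sec:sketch}

\subsection{Verifiable properties are estimable}
Let $a(g)$ be the probability that an amplified verifier accepts $g$. Then $1-\dist(H,\bP)$ is close to the maximum of $a(g)(1-\dist(H_g,H))$ over all colourings $g$. This quantity is an average, over random tuples of vertices, of a function of the colours inside the tuple.

We show that any optimization problem of this kind, with $b$-bit labels on $j$-sets, can be replaced by one with labels on $(j-1)$-sets. The new labels have at most $Kb^2$ bits, where $K$ is polynomial in $Q/\beta$ and independent of $b$. To see this, take an optimal labelling and replace, in several rounds, the label of each $j$-set $S$ by the one which performs best on a few random tuples into which $S$ has been inserted. The same tuples serve all sets in a round. Every other $j$-set in such a tuple consists of a proper subset of $S$ and some fixed vertices, so its label can be stored on a $(j-1)$-subset of $S$. After $k$ steps a single label of at most $(Kb)^{2^k}$ bits remains, and all its values can be compared on one random sample.

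The closest earlier argument is that of Carenini and Seth~\cite{CS}, and ours shares its outline. They express the distance as the optimum of an objective built from the tester, and they describe a near-optimal graph by short vertex labels which record adjacencies to random anchors. They find these labels by boosting, and finish with a subsampling theorem for constraint satisfaction problems~\cite{BCCFM}. Our reduction applies to all arities and alphabets, and returns a problem of the same kind. It can therefore be iterated, and it needs no subsampling theorem. The fact that it only squares the label length is what gives an exponent of the right order. Greedy reassignment in rounds is adapted from the max-cut algorithm in~\cite{GGR}; see also Mathieu and Schudy~\cite{MS}.

\subsection{The exponent is exponential in the uniformity}
Fischer and Fortnow~\cite{FF} separated testing from tolerant testing for strings by placing a locally checkable proof in a small part of the input. A tester can insist on this proof, whereas an estimator has to manage without it. We follow this plan. The difficulty is that the proof must be indexed by $k$-sets and checked on uniformly random vertices.

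Each vertex carries $d=2^{k-2}$ vectors from $\F^b$ and one further bit. The statement to be proved is that the bit is a $d$-linear form in the vectors. Without help, $\Omega_k(b^d)$ vertices are needed to notice this. The proof lists the values of the form when its $d$ arguments are taken from at most $k-1$ different vertices. Each additional vertex allows us to halve the number of arguments under consideration, and so everything reduces to checks of linearity.

\section{Concepts and tools}\label{sec:tools}

We identify a $k$-graph with its edge set and with the indicator function of this set. For injective $x\in V^q$, let $H[x]:=\{e\in\binom{[q]}k:x_e\in H\}$. Random choices are uniform and independent unless we say otherwise. We use the following standard consequences of Hoeffding's bound on the moment generating function~\cite{Hoe}.

\begin{lemma}\label{lem:hoeffding}
Suppose that each of $X_1,\dots,X_N$ is an average of $m$ independent random variables with values in $[0,1]$. (The $X_i$ may depend on each other.) Then
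\begin{enumerate}[label=\rm(\roman*)]
\item $\Pro[|X_i-\E X_i|\ge t]\le2\exp(-2t^2m)$ for all $i\in[N]$ and $t>0$,
\item $\E\max_i(X_i-\E X_i)\le\sqrt{(\ln N)/(2m)}$.
\end{enumerate}
\end{lemma}

The next observation is essentially due to Goldreich and Trevisan~\cite{GT}.

\begin{lemma}\label{lem:canonical}
Suppose that an algorithm makes at most $Q$ queries and that $\min\{kQ,n\}\le q\le n$. Its output on a random relabelling of $H$ can be generated by applying a randomized rule to $H[x]$, where $x\in V^q$ is a random injective tuple. If the algorithm is non-adaptive, the rule reads at most $Q$ entries of $H[x]$, which are chosen independently of $x$ and $H$.
\end{lemma}
\begin{proof}
Run the algorithm and interpret the $i$th distinct vertex that it names as $x_i$. Given the past, $x_i$ is uniform among the unused vertices, just as under a random relabelling. Every query becomes a query to $H[x]$. In the non-adaptive case, the positions of these queries depend only on the coins of the algorithm.
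\end{proof}

Since $\dist(\cdot,\bP)$ is invariant under relabelling and $\binom{kQ}k\le(3Q)^k$, this proves the remark after Theorem~\ref{thm:upper}. In particular,
\begin{equation}\label{eq:testver}
\ver_\bP(\alpha)\le(3\test_\bP(\alpha))^k.
\end{equation}

\section{Local optimization problems: reducing the arity}\label{sec:arity}

\subsection{Patterns and objectives}
Throughout this section we fix $k,q,p,R,n\in\N$ with $n\ge\max\{R,k\}$, and $V=[n]$. A \emph{pattern} is a family $\cD$ of at most $p$ subsets of $[q]$, each of size at most $k$, which is closed under taking subsets and contains all singletons and at least one $k$-set. We write $\cD_j$ for its members of size $j$. We also fix a probability distribution $\mu$ on patterns.

A \emph{sample} is a pair $z=(\cD,x)$, where $\cD$ is a pattern and $x\in V^q$. In a \emph{random sample}, $\cD$ has distribution $\mu$ and $x$ is uniform in $V^q$. We call $z$ \emph{proper} if
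$$\sum_{i\in e}x_i\not\equiv\sum_{i\in e'}x_i\pmod R\qquad\text{for all distinct $e,e'\in\cD$ with $|e|=|e'|$.}$$
In this case $x$ is injective. For given $e,e'$, conditioning on all entries of $x$ except one in $e\sm e'$ shows that the two sums are congruent with probability at most $\lceil n/R\rceil/n\le2/R$. Hence
\begin{equation}\label{eq:proper}
\Pro[\text{a random sample is not proper}]\le p^2/R.
\end{equation}

For $0\le j\le k$, a \emph{$(j,b)$-labelling} is a map $g:\binom Vj\to\{0,1\}^b$. Thus a $(0,b)$-labelling is a single string.

\begin{definition}[Objective]
A \emph{$(j,b)$-objective} $\phi$ assigns to each proper sample $z=(\cD,x)$ a function $\phi_z:(\{0,1\}^b)^{\cD_j}\to[0,1]$, called its \emph{table} at $z$. For a $(j,b)$-labelling $g$, let $\phi(z,g):=\phi_z\big((g(x_e))_{e\in\cD_j}\big)$ if $z$ is proper, and $\phi(z,g):=0$ otherwise. With $z$ a random sample, let
$$\val(\phi,g):=\E\,\phi(z,g)\qquad\text{and}\qquad\opt(\phi):=\max_g\val(\phi,g).$$
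\end{definition}

\subsection{The reduction}
Note that $q$, $p$, $R$ and $\mu$ are the same for both objectives in the next lemma.

\begin{lemma}\label{lem:reduce}
Suppose $j\in[k]$ and $b,m\in\N$, and let $b':=2^{j-1}pRmb$. There is a random variable $\omega$, and for each of its values a map $\phi\mapsto\phi^\omega$ from $(j,b)$-objectives to $(j-1,b')$-objectives, such that the following hold for every $\phi$.
\begin{enumerate}[label=\rm(A\arabic*)]
\item\label{A1} $\opt(\phi^\omega)\le\opt(\phi)$ for every $\omega$.
\item\label{A2} $\E\opt(\phi^\omega)\ge\opt(\phi)-p\sqrt{b/m}$.
\item\label{A3} Each table $\phi^\omega_z$ is determined by $\omega$, $z$ and at most $1+pm$ tables $\phi_{z'}$, where the samples $z'$ depend only on $\omega$ and $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bar p:=\sum_\cD\mu(\cD)|\cD_j|$, so $1\le\bar p\le p$. A \emph{probe} $w=(\cD,e,\pi,y)$ is generated as follows. Choose a pair $(\cD,e)$ with $e\in\cD_j$ with probability $\mu(\cD)/\bar p$, a random bijection $\pi:e\to[j]$, and a random $y\in V^q$. For a $j$-set $S=\{s_1<\dots<s_j\}\subseteq V$, let $w(S)$ be the sample $(\cD,y')$, where $y'_i:=s_{\pi(i)}$ for $i\in e$ and $y'_i:=y_i$ for $i\notin e$. Let $\omega$ consist of independent probes $w_{t,l}$ for $t\in[R]$ and $l\in[m]$. For $t\in[R]$, let $\cC_t$ be the family of $j$-subsets of $V$ whose sum is congruent to $t$ modulo $R$.

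\smallskip\noindent
\textbf{Step 1:} \emph{The new objective.}
We regard a $(j-1,b')$-labelling $h$ as assigning to each $(j-1)$-set $B$ a list of strings $h(B;t,l,e',A)\in\{0,1\}^b$. Here $t\in[R]$, $l\in[m]$, $e'$ is a $j$-set in the pattern of $w_{t,l}$, and $A\subseteq B$. This uses at most $b'$ bits, and any others are ignored.

We decode $h$ into a $(j,b)$-labelling $\dec(h)$. Consider $S\in\cC_t$, $\sigma\in\{0,1\}^b$ and $l\in[m]$, and write $w_{t,l}=(\cD,e,\pi,y)$ and $w_{t,l}(S)=(\cD,y')$. If this sample is not proper, let $\chi_l(h,S,\sigma):=0$. Suppose that it is proper. For each $e'\in\cD_j\sm\{e\}$ we have
\begin{equation}\label{eq:split}
y'_{e'}=A(e')\cup y_{e'\sm e}\ne S,\qquad\text{where }A(e'):=y'_{e'\cap e}\subsetneq S.
\end{equation}
Let $B(e')$ be the lexicographically first $(j-1)$-subset of $S$ containing $A(e')$. Let $\chi_l(h,S,\sigma)$ be the value of the table $\phi_{w_{t,l}(S)}$ at the vector whose $e$-entry is $\sigma$ and whose $e'$-entry is $h(B(e');t,l,e',A(e'))$ for each $e'\ne e$. Finally, let $\dec(h)(S)$ be the lexicographically first $\sigma$ which maximizes $\sum_{l\in[m]}\chi_l(h,S,\sigma)$.

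Given $\omega$ and $S$, the label $\dec(h)(S)$ is determined by the values of $h$ on the $(j-1)$-subsets of $S$ and by the at most $m$ tables $\phi_{w_{t,l}(S)}$. As patterns are closed under taking subsets, the formula
$$\phi^\omega(z,h):=\phi(z,\dec(h))$$
defines a $(j-1,b')$-objective, and \ref{A3} holds. Moreover, $\val(\phi^\omega,h)=\val(\phi,\dec(h))$, which gives \ref{A1}.

\smallskip\noindent
\textbf{Step 2:} \emph{Changing the labels in one class.}
For a $(j,b)$-labelling $g$, let $g^{S\to\sigma}$ be obtained from $g$ by giving $S$ the label $\sigma$. For a random probe $w$, let
$$\psi(g,S,\sigma):=\E\,\phi(w(S),g^{S\to\sigma}).$$
We claim that if $g$ and $g'$ agree outside $\cC_t$, then
\begin{equation}\label{eq:linear}
\val(\phi,g')-\val(\phi,g)=\bar p\,\frac{j!}{n^j}\sum_{S\in\cC_t}\big(\psi(g,S,g'(S))-\psi(g,S,g(S))\big).
\end{equation}
Indeed, in a proper sample $z=(\cD,x)$ at most one $e\in\cD_j$ satisfies $x_e\in\cC_t$. Therefore
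$$\phi(z,g')-\phi(z,g)=\sum_{e\in\cD_j}\sum_{S\in\cC_t}\mathbf 1[x_e=S]\big(\phi(z,g^{S\to g'(S)})-\phi(z,g)\big).$$
If $z$ is not proper, both sides vanish. For fixed $\cD$, $e$ and $S$, the event $x_e=S$ has probability $j!/n^j$. Conditional on it, $z$ is distributed as $w(S)$ for a probe starting with $(\cD,e)$. Taking expectations gives \eqref{eq:linear}.

\smallskip\noindent
\textbf{Step 3:} \emph{A good labelling which can be encoded.}
Let $g_0$ be an optimal labelling for $\phi$. For $t=1,\dots,R$ in turn, let $g_t$ agree with $g_{t-1}$ outside $\cC_t$. For $S\in\cC_t$, let $g_t(S)$ be the lexicographically first $\sigma$ which maximizes
$$X_{S,\sigma}:=\frac1m\sum_{l\in[m]}\phi\big(w_{t,l}(S),g_{t-1}^{S\to\sigma}\big).$$
Condition on the probes of the rounds before $t$. Then $g_{t-1}$ is fixed, and $X_{S,\sigma}$ is an average of $m$ independent variables with mean $\psi(g_{t-1},S,\sigma)$. By the choice of $g_t(S)$,
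$$\psi(g_{t-1},S,g_t(S))\ge X_{S,g_{t-1}(S)}-\max_\sigma\big(X_{S,\sigma}-\psi(g_{t-1},S,\sigma)\big).$$
By Lemma~\ref{lem:hoeffding}(ii), the right-hand side has expectation at least $\psi(g_{t-1},S,g_{t-1}(S))-\sqrt{b/m}$. We insert this into \eqref{eq:linear} and sum over $t$. Since $\sum_t|\cC_t|\le n^j/j!$, we obtain
$$\E\val(\phi,g_R)\ge\opt(\phi)-p\sqrt{b/m}.$$

For \ref{A2} it remains to find $h$ with $\dec(h)=g_R$. Writing $w_{t,l}=(\cD,e,\pi,y)$, let
$$h(B;t,l,e',A):=g_{t-1}(A\cup y_{e'\sm e})$$
if $A\cup y_{e'\sm e}$ is a $j$-set, and let this string be zero otherwise. By \eqref{eq:split}, we have $\chi_l(h,S,\sigma)=\phi(w_{t,l}(S),g_{t-1}^{S\to\sigma})$ for all $S\in\cC_t$, $l$ and $\sigma$. Thus $\dec(h)(S)=g_t(S)=g_R(S)$.
\end{proof}

\subsection{Estimating the optimum}
We now apply Lemma~\ref{lem:reduce} once for each $j\in[k]$.

\begin{lemma}\label{lem:opt}
Suppose $1/\epsilon\in\N$ and $R=p^2/\epsilon$, and let $K:=2^kp^5/\epsilon^3$. There is a randomized algorithm which non-adaptively reads at most $(Kb)^{2^{k+1}}$ tables of a $(k,b)$-objective $\phi$, and whose output is $\opt(\phi)\pm(6k+1)\epsilon$ with probability at least $2/3$.
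\end{lemma}
\begin{proof}
Let $\phi^{(k)}:=\phi$ and $b_k:=b$. For $j=k,\dots,1$, apply Lemma~\ref{lem:reduce} to $\phi^{(j)}$ with $m_j:=p^2b_j/\epsilon^2$ and fresh randomness. This gives a $(j-1,b_{j-1})$-objective $\phi^{(j-1)}$, where
$$b_{j-1}=2^{j-1}pRm_jb_j\le Kb_j^2.$$
Hence $Kb_j\le(Kb)^{2^{k-j}}$ for all $0\le j\le k$. By \ref{A1} and \ref{A2}, the difference $\opt(\phi)-\opt(\phi^{(0)})$ is non-negative and has expectation at most $k\epsilon$. So it is at most $6k\epsilon$ with probability at least $5/6$.

The algorithm draws $m_0:=2b_0/\epsilon^2$ random samples $z$. For each of the $2^{b_0}$ possible $(0,b_0)$-labellings $h$, it computes the average of $\phi^{(0)}(z,h)$ over these samples, and it outputs the largest average. By Lemma~\ref{lem:hoeffding}(i), this is $\opt(\phi^{(0)})\pm\epsilon$ except with probability at most $2^{b_0+1}\exp(-4b_0)<1/6$. By \ref{A3}, the tables of $\phi$ that are needed depend only on the random choices, and their number is at most
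$$m_0\prod_{j=1}^k(1+pm_j)\le\prod_{j=0}^kKb_j\le(Kb)^{2^{k+1}}.\qedhere$$
\end{proof}

\section{Verifiable properties are estimable}\label{sec:upper}

To apply Lemma~\ref{lem:opt}, we express the distance to $\bP$ through an objective each of whose tables depends on a single edge query.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Suppose that the verifier uses $q_0\le kQ$ vertices and the set $\Sigma\subseteq\{0,1\}^b$. By Lemma~\ref{lem:hoeffding}(i), there is an odd $\ell=O(\log(2/\beta))$ such that the majority vote of $\ell$ independent runs satisfies Definition~\ref{def:ver}(i) and (ii) with $1-\beta/2$ and $\beta/2$ in place of $2/3$ and $1/3$. Let $a(g)$ be the probability that this vote accepts $g$. For the input $H$, let $\Delta:=\dist(H,\bP)$ and
$$\Phi(g):=a(g)\big(1-\dist(H_g,H)\big).$$
We claim that
\begin{equation}\label{eq:Phi}
\max_g\Phi(g)=1-\Delta\pm\beta/2.
\end{equation}
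A suitable colouring of a closest member of $\bP$ has $\Phi(g)\ge(1-\beta/2)(1-\Delta)$, which gives the lower bound. If $H_g$ is $\beta/2$-far from $\bP$, then $\Phi(g)\le\beta/2$. Otherwise $\dist(H_g,H)\ge\Delta-\beta/2$. In both cases the upper bound follows.

Let
$$q:=\ell q_0+k,\qquad p:=2^{k+2}\ell Q,\qquad\epsilon:=1/\lceil14k/\beta\rceil,\qquad R:=p^2/\epsilon,\qquad K:=2^kp^5/\epsilon^3.$$
Then $K\le C^kQ^5\beta^{-4}$ for an absolute constant $C$. If $n<R$, we read all of $H$ with at most $K^k$ queries. So assume $n\ge R$.

Split $[q]$ into $\ell$ blocks of size $q_0$ and one block $e^*$ of size $k$. On the first $\ell$ blocks place independent copies $F_1,\dots,F_\ell$ of the random $k$-graph of the verifier. Let $\cD$ consist of all singletons and all subsets of members of $F_1\cup\dots\cup F_\ell\cup\{e^*\}$. Then $|\cD|\le(2^k+k)(\ell Q+1)\le p$, so $\cD$ is a pattern. Let $\mu$ be its distribution.

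We define a $(k,b)$-objective $\phi$. Consider a proper sample $z=(\cD,x)$ and labels $\sigma=(\sigma_e)_{e\in\cD_k}$. If exactly one of $\sigma_{e^*}\in\Sigma$ and $x_{e^*}\in H$ holds, let $\phi_z(\sigma):=0$. Otherwise, let $\phi_z(\sigma)$ be the probability that the majority accepts when the $i$th run sees $F_i$, the $i$th block of $x$ and the colours $(\sigma_e)_{e\in F_i}$. The table $\phi_z$ is determined by the single query $x_{e^*}$.

The same recipe makes sense whenever each block of $x$ is injective. Conditional on this event, its expectation for the labelling $g$ is exactly $\Phi(g)$. The event contains the event that $z$ is proper, which has probability at least $1-\epsilon$ by \eqref{eq:proper}. Hence $\val(\phi,g)=\Phi(g)\pm\epsilon$ for every $g$.

Our estimator runs the algorithm of Lemma~\ref{lem:opt} and subtracts its output from $1$. It makes at most $(Kb)^{2^{k+1}}$ non-adaptive queries. By \eqref{eq:Phi}, with probability at least $2/3$ its error is at most $\beta/2+(6k+2)\epsilon\le\beta$.
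\end{proof}

\section{Estimable properties are blow-up reducible}\label{sec:blow}

The remaining implication follows from a second moment argument. Qualitative links between estimation and blow-ups are familiar from the theory of graph limits, see~\cite{BCLSSV}.

\begin{lemma}\label{lem:blow}
There is an absolute constant $C$ such that $\blow_\bP(\alpha)\le Ck^2\alpha^{-3}\est_\bP(\alpha/8)^2$ for every $k$-graph property $\bP$ and all $\alpha\in(0,1)$.
\end{lemma}
\begin{proof}
Let $Q:=\est_\bP(\alpha/8)$. Take the median of $O(\log(2/\alpha))$ runs of an $(n,\alpha/8)$-estimator and truncate it to $[0,1]$. The result is $\dist(G,\bP)\pm\alpha/8$ with probability at least $1-\alpha/8$, for every input $G$. By Lemma~\ref{lem:canonical}, there is therefore an $s=O(kQ\log(2/\alpha))$ with $s\ge k$ such that for each $n\ge s$ some function $\theta$ with values in $[0,1]$ satisfies
\begin{equation}\label{eq:f}
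f(G):=\E\,\theta(G[v])=\dist(G,\bP)\pm\alpha/4\qquad\text{for all $k$-graphs $G$ on $V$.}
\end{equation}
Here $v\in V^s$ is a random injective tuple.

Let $r:=\lceil180s^2/\alpha^2\rceil$ and $n\ge r$. Let $x\in V^r$ and $v,v'\in V^s$ be independent random injective tuples, and let $X:=f(H\langle x\rangle)$. With probability at least $1-4s^2/r$, the $2s$ entries of $(v,v')$ are distinct modulo $r$. Conditional on this, their images under $w\mapsto x_{\bar w}$ form a random injective $2s$-tuple. The distribution of such a tuple has total variation distance at most $s^2/r$ from that of $(v,v')$. Hence
$$\E X=f(H)\pm5s^2/r\qquad\text{and}\qquad\E X^2=f(H)^2\pm5s^2/r.$$
So $\E(X-f(H))^2\le15s^2/r\le\alpha^2/12$, and $X=f(H)\pm\alpha/2$ with probability at least $2/3$. Now apply \eqref{eq:f} to both $H$ and $H\langle x\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Accepting if and only if an $(n,\alpha/2)$-estimator returns at most $\alpha/2$ shows that $\test_\bP(\alpha)\le\est_\bP(\alpha/2)$. Since $H\langle x\rangle$ is determined by $H[x]$, and since inputs with fewer than $\blow_\bP(\alpha)$ vertices can be read completely, we have $\est_\bP(\alpha)\le\blow_\bP(\alpha)^k$. Theorem~\ref{thm:upper} gives
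$$\est_\bP(\alpha)\le\big(C^k\ver_\bP(\alpha/2)^5\alpha^{-4}\big)^{2^{k+1}}.$$
Together with \eqref{eq:testver} and Lemma~\ref{lem:blow}, these inequalities lead from any of the four functions to any other, each being used at most once. Along such a chain the argument shrinks by a factor of at most $16$, and the resulting exponent is $O(k2^k)$. As all four functions are non-increasing, the theorem follows.
\end{proof}

\section{Multilinearity can be checked on few vertices}\label{sec:forms}

In this section and the next we fix $k\ge3$ and put
$$r:=k-1,\qquad d:=2^{r-1},\qquad W:=\F^b.$$
Implicit constants depend only on $k$. For $I\subseteq[d]$, an \emph{$I$-form} is a map $W^I\to\F$ which is linear in each argument. Equivalently, it is a linear function of the tensor $\otimes a:=\bigotimes_{i\in I}a_i$, where $a\in W^I$. We use the minimum distance of the Reed--Muller code:
\begin{equation}\label{eq:RM}
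\begin{minipage}[c]{0.85\textwidth}\em
a non-zero polynomial function of degree at most $d$ on a vector space over $\F$ is non-zero on at least a $2^{-d}$-proportion of the points.
\end{minipage}
\end{equation}
In particular, this applies to non-zero $I$-forms.

The first lemma will show that a random form looks like a random function on small samples. A sharper estimate of this type was proved by Bhrushundi, Harsha, Hatami, Kopparty and Kumar~\cite{BHHKK}.

\begin{lemma}\label{lem:indep}
Suppose $s\le(b/2)^d$ and let $a^1,\dots,a^s\in W^d$ be random. Then $\otimes a^1,\dots,\otimes a^s$ are linearly independent with probability at least $1-sd2^{-b/2}$.
\end{lemma}
\begin{proof}
It suffices to show for all $j\ge0$ that if $U\subseteq W^{\otimes j}$ is a subspace with $\dim U<(b/2)^j$ and $a\in W^j$ is random, then $\Pro[\otimes a\in U]\le j2^{-b/2}$. For $j=0$ we have $U=\{0\}$ and $\otimes a=1$. For $j\ge1$ and $w\in W$, let $U_w:=\{t\in W^{\otimes(j-1)}:w\otimes t\in U\}$. Call $w$ \emph{heavy} if $\dim U_w\ge(b/2)^{j-1}$. For linearly independent vectors $w$, the sum of the spaces $w\otimes U_w\subseteq U$ is direct. So the heavy vectors span a space of dimension less than $b/2$, and $a_1$ is heavy with probability at most $2^{-b/2}$. If $a_1$ is not heavy, apply the induction hypothesis to $U_{a_1}$.
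\end{proof}

A map between finite sets is \emph{balanced} if all points of its codomain have equally many preimages. For the rest of this section, $u=(u_1,\dots,u_d):V\to W^d$ is balanced and $u_I:=(u_i)_{i\in I}$.

The next lemma says that an array whose rows and columns are close to forms is close to a single form. It is a variant of the robust testability of tensor product codes (see e.g.~\cite{DSW}), and its proof uses self-correction as in Blum, Luby and Rubinfeld~\cite{BLR}.

\begin{lemma}\label{lem:glue}
Suppose $I,J\subseteq[d]$ are disjoint and non-empty. For each $v\in V$, let $A_v$ be a $J$-form and let $B_v$ be an $I$-form. For random $v,v'\in V$, let
$\epsilon:=\Pro[A_v(u_J(v'))\ne B_{v'}(u_I(v))]$.
Then there is an $(I\cup J)$-form $T$ such that
$$\Pro[A_v\ne T(u_I(v),\cdot)]=O(\epsilon)\qquad\text{and}\qquad\Pro[B_{v'}\ne T(\cdot,u_J(v'))]=O(\epsilon).$$
\end{lemma}
\begin{proof}
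Call $v$ \emph{good} if $A_v(u_J(v'))\ne B_{v'}(u_I(v))$ for less than a $4^{-d}/3$-proportion of all $v'$. The proportion of vertices which are not good is at most $3\cdot4^d\epsilon$. We may assume that this is less than $2^{-d}$, as otherwise any $T$ will do. We first observe that
\begin{equation}\label{eq:relation}
\text{if $v_1,\dots,v_s$ are good, $s\le3\cdot2^d$ and $\textstyle\sum_i\otimes u_I(v_i)=0$, then $\textstyle\sum_iA_{v_i}=0$.}
\end{equation}
Indeed, $\sum_iA_{v_i}(u_J(v'))=\sum_iB_{v'}(u_I(v_i))=0$ for more than a $(1-2^{-d})$-proportion of all $v'$, so \eqref{eq:RM} applies.

Given $a\in W^I$, write each $a_i$ as $c_i+(a_i+c_i)$ with $c_i\in W$ random, and expand $\otimes a$. This gives $2^{|I|}$ terms $\otimes a'$, where each $a'$ is uniform in $W^I$. Since $u$ is balanced, with positive probability every $a'$ equals $u_I(v)$ for some good $v$. So $\otimes a=\sum_{i=1}^s\otimes u_I(v_i)$ for some good $v_1,\dots,v_s$ with $s\le2^d$. Put $T(a,\cdot):=\sum_iA_{v_i}$.

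By \eqref{eq:relation}, this does not depend on the choice of such a representation, and it is additive in each $a_i$. So $T$ is a form, and $T(u_I(v),\cdot)=A_v$ for all good $v$. It follows that $B_{v'}(u_I(v))=T(u_I(v),u_J(v'))$ with probability $1-O(\epsilon)$. Together with \eqref{eq:RM}, this gives the second assertion.
\end{proof}

Let $\cV$ be the set of all $\bv=(v_1,\dots,v_d)\in V^d$ with at most $r$ distinct entries. A pair $(i,\bv)\in[d]\times V^d$ is \emph{admissible} if $|\{v_{i'}:i'\ne i\}|\le r-1$. In this case the tuple $\bv^{i\to w}$, obtained by replacing the $i$th entry with $w$, lies in $\cV$ for every $w\in V$. We say that $\bv$ is \emph{supported on} $x\in V^r$ if each entry of $\bv$ is an entry of $x$. The following lemma is the source of the exponent in Theorem~\ref{thm:lower}.

\begin{lemma}\label{lem:halving}
There is a constant $C_0=C_0(k)$ such that the following holds. Suppose $F:\cV\to\F$. Suppose that for each admissible $(i,\bv)$ we are given a linear form $\ell_{i,\bv}$ on $W$ which does not depend on the $i$th entry of $\bv$. Suppose that with probability at least $1-\epsilon$, a random $x\in V^r$ satisfies
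$$F(\bv)=\ell_{i,\bv}(u_i(v_i))\qquad\text{for all admissible $(i,\bv)$ with $\bv$ supported on $x$.}$$
Then there is a $[d]$-form $T$ such that $F(v,\dots,v)=T(u(v))$ for all but at most $C_0\epsilon|V|$ vertices $v$.
\end{lemma}
\begin{proof}
We say that an event holds \emph{typically} if it has probability $1-O(\epsilon)$. Consider $0\le j\le r-1$ and let $s:=r-1-j$. For $I\subseteq[d]$ with $|I|=2^j$, a map $\tau:[d]\sm I\to[s]$, a tuple $w\in V^s$ and $z\in V$, let $F_\tau(w;z)$ be the value of $F$ at the tuple whose $i$th entry is $z$ for $i\in I$ and $w_{\tau(i)}$ for $i\notin I$. We prove by induction on $j$ that for all such $I$ and $\tau$ there are $I$-forms $T_{\tau,w}$ such that a random pair $(w,v)\in V^s\times V$ typically satisfies
\begin{equation}\label{eq:ind}
F_\tau(w;z)=T_{\tau,w}(u_I(z))\qquad\text{for all }z\in\{w_1,\dots,w_s,v\}.
\end{equation}
For $j=0$ this follows from the assumption with $x=(w,v)$. For $j=r-1$ we have $s=0$ and $I=[d]$, so \eqref{eq:ind} proves the lemma.

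Suppose $j\ge1$ and split $I$ into two sets $I_0,I_1$ of size $2^{j-1}$. Let $F_\tau(w;z_0,z_1)$ be defined like $F_\tau(w;z)$, but with $z_0$ in the positions $I_0$ and $z_1$ in the positions $I_1$. This makes sense as $s+2\le r$. We apply the induction hypothesis, in which the fixed tuple has length $s+1$, in three ways:
\begin{itemize}
\item to $I_1$, extending $\tau$ by sending $I_0$ to $s+1$, which gives $I_1$-forms $A_{w,v}$;
\item to $I_0$, extending $\tau$ by sending $I_1$ to $s+1$, which gives $I_0$-forms $B_{w,v}$;
\item for each $t\in[s]$ to $I_1$, extending $\tau$ by sending $I_0$ to $t$, which gives $I_1$-forms $A^t_{w,v}$.
\end{itemize}
Thus a random triple $(w,v,v')\in V^s\times V\times V$ typically satisfies
\begin{align}
F_\tau(w;v,z)&=A_{w,v}(u_{I_1}(z))&&\text{for }z\in\{v,v'\},\label{eq:row}\\
F_\tau(w;z,v')&=B_{w,v'}(u_{I_0}(z))&&\text{for }z\in\{w_1,\dots,w_s,v\},\label{eq:col}\\
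F_\tau(w;w_t,z)&=A^t_{w,v}(u_{I_1}(z))&&\text{for }t\in[s]\text{ and }z\in\{w_t,v'\}.\label{eq:special}
\end{align}
By \eqref{eq:row} and \eqref{eq:col}, typically $A_{w,v}(u_{I_1}(v'))=B_{w,v'}(u_{I_0}(v))$. Apply Lemma~\ref{lem:glue} for each $w$ separately. Its error bound is linear, so averaging over $w$ gives $I$-forms $T_{\tau,w}$ such that typically
\begin{equation}\label{eq:glued}
A_{w,v}=T_{\tau,w}(u_{I_0}(v),\cdot)\qquad\text{and}\qquad B_{w,v'}=T_{\tau,w}(\cdot,u_{I_1}(v')).
\end{equation}
Now \eqref{eq:row} with $z=v$ gives \eqref{eq:ind} for $z=v$.

Next let $t\in[s]$. By \eqref{eq:col}--\eqref{eq:glued}, typically
$$A^t_{w,v}(u_{I_1}(v'))=F_\tau(w;w_t,v')=T_{\tau,w}(u_{I_0}(w_t),u_{I_1}(v')).$$
The forms $A^t_{w,v}$ and $T_{\tau,w}(u_{I_0}(w_t),\cdot)$ do not depend on $v'$, so by \eqref{eq:RM} they are typically equal. Hence \eqref{eq:special} with $z=w_t$ gives \eqref{eq:ind} for $z=w_t$.
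\end{proof}

\section{A property which is easy to test and hard to estimate}\label{sec:lower}

We now prove Theorem~\ref{thm:lower}. Let $b$ be sufficiently large in terms of $k$, let $D:=db+1$, and let $n$ be a multiple of $2^D$. Terms $o(1)$ tend to zero as $b\to\infty$, uniformly in $n$. We identify $\F^D$ with $W^d\times\F$ and fix a linear order on it. With $C_0$ from Lemma~\ref{lem:halving}, and with an integer $C_1=C_1(k)$ to be chosen below, let
\begin{gather*}
\epsilon_0:=\frac1{2C_0+2},\qquad M:=2^dD,\qquad N:=\lceil2DM/\epsilon_0\rceil,\\
p:=C_1b^3,\qquad\delta:=\frac1{100p},\qquad\gamma:=\frac{\delta}{2kr^d},\qquad L:=\lceil10r^d/\gamma\rceil.
\end{gather*}
Thus $M=O(b)$, $N=O(b^2)$ and $L=O(p)$.

\subsection{The basic test}
Given a $k$-graph $G$ on $V$, the test $\bB$ chooses at random
\begin{itemize}
\item tuples $Z_1,\dots,Z_M\in V^{k-1}$ and vertices $c_1,\dots,c_L$,
\item vertices $y_1,\dots,y_M$ and $z_1,\dots,z_r$, and tuples $x^1,\dots,x^N\in V^r$.
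\end{itemize}
It rejects if any two of the chosen vertices coincide. The vertices in the second item are called \emph{active}. For each active $v$, let
$$\lambda(v):=\big(G(Z_i\cup\{v\})\big)_{i\in[M]}\in\F^M.$$

A \emph{guess} consists of an affine map $A:\F^M\to\F^D$ and a map $\kappa:[r]^d\to[L]$. Given a guess, write $A\lambda(v)=(\hat u(v),\hat h(v))\in W^d\times\F$. Suppose that the entries of $\bv\in\cV$ are among the $y_i$ and the entries of the $x^l$. We define $F(\bv)$ as follows. List the distinct entries of $\bv$ in order of first appearance, and append $z_1,z_2,\dots$ until the list has length $r$. Sort it by the values $A\lambda(\cdot)$, keeping the order in case of ties, and call the result $s_1,\dots,s_r$. Let $\tau_i$ be the least index with $s_{\tau_i}=v_i$, let $\tau:=(\tau_1,\dots,\tau_d)$, and put
$$F(\bv):=G(\{s_1,\dots,s_r,c_{\kappa(\tau)}\}).$$
The guess \emph{succeeds} if \ref{B1} holds and every $x\in\{x^1,\dots,x^N\}$ satisfies \ref{B2} and \ref{B3}.
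\begin{enumerate}[label=\rm(B\arabic*)]
\item\label{B1} The affine span of $A\lambda(y_1),\dots,A\lambda(y_M)$ is $\F^D$.
\item\label{B2} For every admissible $(i,\bv)$ with $\bv$ supported on $x$, there is a linear form $\ell$ on $W$ such that $F(\bv^{i\to w})=\ell(\hat u_i(w))$ for all $w\in\{v_i,y_1,\dots,y_M\}$.
\item\label{B3} $F(x_1,\dots,x_1)=\hat h(x_1)$.
\end{enumerate}
The test accepts if some guess succeeds. Its acceptance probability $a(G)$ depends only on the isomorphism class of $G$.

Computing $\lambda$ on the active vertices takes $O(MN)$ queries. Conditions \ref{B2} and \ref{B3} involve $O(MN)$ sets $\{s_1,\dots,s_r\}$, and these do not depend on $G$ or on the guess. A fixed guess combines them with at most $r^d$ of the vertices $c_i$. None of these counts depends on $L$. So we can choose $C_1$ such that, once the vertices have been chosen,
\begin{equation}\label{eq:width}
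\begin{minipage}[c]{0.85\textwidth}\em
for each guess there is a list of at most $p$ $k$-sets, independent of $G$ and including those used for $\lambda$, such that the values of $G$ on this list determine whether the guess succeeds.
\end{minipage}
\end{equation}
Moreover, $\bB$ can be run non-adaptively with $O(pL)=O(p^2)$ queries.

\subsection{Two kinds of inputs}
For $\xi:V\to\F^D$, let $H_\xi$ consist of all $k$-sets $S$ with
$$\sum_{\{v,v'\}\in\binom S2}\langle\xi(v),\xi(v')\rangle=1,$$
where $\langle\cdot,\cdot\rangle$ is the standard bilinear form. Call $\xi$ \emph{structured} if $\xi(v)=(u(v),T(u(v)))$ for some balanced $u:V\to W^d$ and some non-zero $[d]$-form $T$. We will compare structured maps with balanced maps $\xi:V\to\F^D$.

Write $\rho(G):=|G|/\binom nk$. For both kinds of $\xi$,
\begin{equation}\label{eq:density}
\rho(H_\xi)=1/2\pm O(2^{-D/2}).
\end{equation}
Indeed, let $\nu$ be the distribution of $\xi(v)$ for random $v$, so $\|\nu\|_2^2\le2^{1-D}$. Choose $k$ vertices independently and condition on all but two. The bias of the defining sum then has the form $\sum_{s,t}(-1)^{\langle s,t\rangle}f(s)f'(t)$ with $|f|=|f'|=\nu$. The matrix $((-1)^{\langle s,t\rangle})$ has operator norm $2^{D/2}$, so the bias is at most $2^{1-D/2}$ in absolute value. Repeated vertices have probability $O(2^{-D})$, and \eqref{eq:density} follows.

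If $\bB$ is run on $H_\xi$ and the chosen vertices are distinct, then
\begin{equation}\label{eq:lambda}
\lambda(v)=\big(\langle\xi(v),\zeta_i\rangle+\eta_i\big)_{i\in[M]},
\end{equation}
where $\zeta_i$ is the sum of $\xi$ over the entries of $Z_i$, and $\eta_i$ is the sum of $\langle\xi(w),\xi(w')\rangle$ over the pairs of entries of $Z_i$.

\begin{lemma}\label{lem:complete}
If $\xi$ is structured, then there is a $k$-graph $G$ with $\dist(G,H_\xi)\le\delta/2$ and $a(G)\ge9/10$.
\end{lemma}
\begin{proof}
Choose disjoint sets $Y_\tau\subseteq V$ of size $\lfloor\gamma n\rfloor\ge\gamma n/2$, one for each $\tau\in[r]^d$, and let $Y$ be their union. For $c\in Y_\tau$ and $s_1,\dots,s_r\in V\sm Y$ with $\xi(s_1)<\dots<\xi(s_r)$, put
$$G(\{s_1,\dots,s_r,c\}):=T\big(u_1(s_{\tau_1}),\dots,u_d(s_{\tau_d})\big).$$
On all other $k$-sets let $G$ agree with $H_\xi$. Then $\dist(G,H_\xi)\le k|Y|/n\le\delta/2$. Consider the following events.
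\begin{enumerate}[label=\rm(E\arabic*)]
\item\label{E1} The chosen vertices have distinct values under $\xi$, and none of them apart from $c_1,\dots,c_L$ lies in $Y$.
\item\label{E2} Each $Y_\tau$ contains some $c_i$.
\item\label{E3} The linear span of $\zeta_1,\dots,\zeta_M$ and the affine span of $\xi(y_1),\dots,\xi(y_M)$ both equal $\F^D$.
\end{enumerate}
There are $O(b^3)$ chosen vertices, all but $O(b^2)$ of them are among the $c_i$, and $|Y|/n=O(b^{-3})$. So \ref{E1} has probability $1-o(1)$. Event \ref{E2} fails with probability at most $r^d\exp(-\gamma L/2)\le1/100$.

Since $T\ne0$ and $d\ge2$, every non-zero linear functional of $\xi(v)$ is a non-constant polynomial of degree at most $d$ in $u(v)$. By \eqref{eq:RM}, it takes each value with probability at least $2^{-d}$. Conditioning on all but one entry of $Z_i$ shows the same for functionals of $\zeta_i$. A union bound over hyperplanes shows that \ref{E3} fails with probability at most $3\cdot2^D(1-2^{-d})^M=o(1)$.

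Suppose all three events hold. Then \eqref{eq:lambda} is valid for all active $v$, and there is an affine map $A$ with $A\lambda(v)=\xi(v)$ for all of them. Choose $\kappa$ with $c_{\kappa(\tau)}\in Y_\tau$ for all $\tau$. For this guess, $F(\bv)=T(u_1(v_1),\dots,u_d(v_d))$ wherever $F$ is defined. So the guess succeeds.
\end{proof}

\begin{lemma}\label{lem:sound}
If $\xi$ is balanced and $\dist(G,H_\xi)\le\delta$, then $a(G)\le1/10$.
\end{lemma}
\begin{proof}
Modify $\bB$ as follows. Do not reject when chosen vertices coincide, define $\lambda(v)$ for all $v\in V$ by \eqref{eq:lambda}, and let $G$ vanish on sets of size less than $k$. The two tests agree unless two chosen vertices coincide, or $G$ and $H_\xi$ differ on one of the at most $p$ random $k$-sets used for $\lambda$. This has probability at most $p\delta+o(1)=1/100+o(1)$. So it suffices to show that the modified test accepts with probability $o(1)$.

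Fix all choices other than $x^1,\dots,x^N$, and fix a guess satisfying \ref{B1}. Then $A\lambda$ is the composition of $\xi$ with an affine map from $\F^D$ to itself. By \ref{B1} this map is surjective, and hence bijective. So $(\hat u,\hat h):V\to\F^D$ is balanced.

The recipe for $F$ now defines a function on all of $\cV$ which does not depend on $x^1,\dots,x^N$. By \ref{B1}, for each admissible $(i,\bv)$ there is at most one linear form $\ell$ such that $F(\bv^{i\to y_t})=\ell(\hat u_i(y_t))$ for all $t\in[M]$. Call it $\ell_{i,\bv}$, and let $\ell_{i,\bv}:=0$ if there is none. This form does not depend on the $i$th entry of $\bv$.

Let $\epsilon$ be the probability that a random $x\in V^r$ violates \ref{B2} or \ref{B3}. By Lemma~\ref{lem:halving}, applied with $\hat u$, there is a $[d]$-form $T$ with $\Pro[\hat h(v)\ne T(\hat u(v))]\le(C_0+1)\epsilon$. As $(\hat u,\hat h)$ is balanced, this probability equals $1/2$. Hence $\epsilon\ge\epsilon_0$, and the guess succeeds with probability at most $(1-\epsilon_0)^N\le\exp(-2DM)$. There are $2^{D(M+1)}L^{r^d}\le2^{2DM}$ guesses, so a union bound completes the proof.
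\end{proof}

\subsection{The property}
We add a multiple of the edge density to $a(G)$. This ensures that a small shortfall can always be repaired with few edges, which makes the property testable at every scale.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $b_0=b_0(k)$ be sufficiently large. If $n$ is an odd multiple of $2^{db+1}$ for some (necessarily unique) $b\ge b_0$, let an $n$-vertex $k$-graph $G$ satisfy $\bP$ if and only if
$$\Psi(G):=a(G)+8p\big(\rho(G)-1/2\big)\ge1/2.$$
For all other $n$, let every $n$-vertex $k$-graph satisfy $\bP$. Then $\bP$ is decidable and closed under isomorphism. We need only consider $n$ of the first kind.

\smallskip\noindent
\textbf{Step 1:} \emph{Testing.}
Suppose $G\notin\bP$. Then $\rho(G)\le3/4$. Add a random non-edge to $G$. By \eqref{eq:width}, a successful guess remains successful except with probability at most $4p/\binom nk$. So $a(G)$ drops by at most this amount in expectation, and some non-edge increases $\Psi$ by at least $4p/\binom nk$. Repeating this until $\bP$ is reached gives
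$$\dist(G,\bP)\le\frac{1/2-\Psi(G)}{4p}+\binom nk^{-1}.$$
If $\binom nk\le2/\alpha$, the tester reads the whole input. Otherwise, every $G$ which is $\alpha$-far from $\bP$ has $\Psi(G)<1/2-2p\alpha$. So it suffices to determine $\rho(G)$ up to $\alpha/16$ and $a(G)$ up to $p\alpha/2$, each with probability at least $5/6$. The first task takes $O(\alpha^{-2})$ random queries. If $p\alpha\ge1$, the value $1/2$ solves the second. If $p\alpha<1$, we run $\bB$ independently $O((p\alpha)^{-2})$ times, at a cost of $O(p^2)$ queries each. Altogether we make $O(\alpha^{-2})$ non-adaptive queries.

\smallskip\noindent
\textbf{Step 2:} \emph{Estimating.}
Note that $8p\delta=2/25$ and $p2^{-D/2}=o(1)$. So by \eqref{eq:density} and Lemmas~\ref{lem:complete} and~\ref{lem:sound}, the $k$-graph $H_\xi$ is $\delta/2$-close to $\bP$ if $\xi$ is structured, and $\delta$-far from $\bP$ if $\xi$ is balanced.

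Let $\xi_0:V\to\F^D$ be a random balanced map. Let $\xi_1:=(u,T\circ u)$, where $u:V\to W^d$ is a random balanced map and $T$ is a random $[d]$-form. Then $\xi_1$ is structured with probability $1-o(1)$. Consider any algorithm, possibly adaptive, which makes $Q\le(b/2)^d/k$ queries. It names at most $s:=kQ$ vertices. We reveal the value of $\xi$ at a vertex when it is first named; these values determine all answers. Both distributions are invariant under permutations of $V$. So the run can be simulated by handing out $\xi(1),\dots,\xi(s)$ in this order, whichever vertices are named.

Sampling $s$ points of $V$ with and without replacement differ by at most $s^2/n=o(1)$ in total variation. Hence $(\xi_0(i))_{i\in[s]}$ and $(u(i))_{i\in[s]}$ are both within $o(1)$ of uniform. By Lemma~\ref{lem:indep}, the tensors $\otimes u(i)$ are linearly independent with probability $1-o(1)$, and then the values $T(u(i))$ are independent uniform bits. So $(\xi_1(i))_{i\in[s]}$ is also within $o(1)$ of uniform. The output distributions on $H_{\xi_0}$ and $H_{\xi_1}$ therefore differ by $o(1)$. Thus more than $(b/2)^d/k$ queries are needed to distinguish $\delta/2$-close inputs from $\delta$-far ones with probability $2/3$.

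An $(n,\beta)$-estimator makes this distinction if $\beta\le\delta/4=1/(400C_1b^3)$. For small $\beta$, the largest such $b$ is $\Omega(\beta^{-1/3})$. Hence $\est_\bP(\beta)=\Omega(\beta^{-d/3})$, and $d/3=2^k/12$.
\end{proof}

\section{Applications}\label{sec:app}

Fix a $k$-graph $F$ on $[\ell]$ with at least one edge. Let $t(F,H)$ be the probability that a random injective $x\in V^\ell$ satisfies $x_e\in H$ for all $e\in F$. In this section, implicit constants may depend on everything except $n$, $\alpha$, $\beta$ and the input.

\subsection{Estimating the distance to a homomorphism density}
It is shown in~\cite{JKKO} that having $t(F,H)$ in a given interval is testable. We obtain a polynomial estimator for this property.

\begin{corollary}
Suppose $0<s<s'<1$ and let $\bP$ be the property that $s\le t(F,H)\le s'$. Then $\est_\bP(\beta)=O\big(\beta^{-(10\ell+4)2^{k+1}}\big)$.
\end{corollary}
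\begin{proof}
By Theorem~\ref{thm:upper}, it suffices to give a non-adaptive tester with $O(\alpha^{-2\ell})$ queries. Small inputs can be read completely, so assume $n\ge2\ell/\alpha$ and $|F|/\binom nk\le s'-s$. Then changing one edge cannot move $t(F,H)$ across $[s,s']$. Let $\eta:=\min\{1-s,s'\}(\alpha/2)^\ell$.

As in~\cite{JKKO}, we modify $H$ inside a small vertex set. If $t(F,H)<s$, then making a random set of $\lfloor\alpha n\rfloor$ vertices complete raises $t(F,H)$ by at least $\eta$ in expectation. If $t(F,H)>s'$, then making it empty lowers $t(F,H)$ by at least $\eta$ in expectation. In both cases at most $\alpha\binom nk$ edges change, and we can change them one at a time. So if $H$ is $\alpha$-far from $\bP$, then $t(F,H)\notin[s-\eta,s'+\eta]$. By Lemma~\ref{lem:hoeffding}(i), this can be detected from $O(\eta^{-2})$ random tuples.
\end{proof}

\subsection{Estimating Ramsey multiplicities}
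Lemma~\ref{lem:opt} also applies directly to optimization over edge colourings. For $c\in\N$, let $m_c(F,H)$ be the minimum of $\sum_{i=1}^ct(F,H_i)$ over all partitions of the edges of $H$ into $H_1,\dots,H_c$.

\begin{corollary}
There is an algorithm which makes $O(\beta^{-6\cdot2^k})$ non-adaptive queries to $H$ and whose output is $m_c(F,H)\pm\beta$ with probability at least $2/3$.
\end{corollary}
\begin{proof}
Use the single pattern consisting of all singletons of $[\ell]$ and all subsets of edges of $F$. Interpret labels as colours via a surjection $\{0,1\}^c\to[c]$. Let $\phi_z$ be $0$ if the sets $x_e$ with $e\in F$ are all edges of $H$ and all have the same colour, and $1$ otherwise. Each table is determined by $|F|$ queries. With $\epsilon:=1/\lceil7k/\beta\rceil$ and $R$ as in Lemma~\ref{lem:opt}, we have $\opt(\phi)=1-m_c(F,H)\pm\epsilon$ by \eqref{eq:proper}. Now apply Lemma~\ref{lem:opt}, or read all of $H$ if $n<R$.
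\end{proof}

\end{document}
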